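# Polynomial progressions along the primes: beyond every power of the logarithm

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wooley and Ziegler proved that every set of integers of positive upper density contains a progression $x,x+P_1(p-1),\dots,x+P_k(p-1)$ with $p$ prime, provided that $P_j(0)=0$. For polynomials of distinct degrees, the best known quantitative version requires density $(\log N)^{-c}$ in $\{1,\dots,N\}$, for a small $c>0$. We show that density $(\log N)^{-A}$ suffices for every $A$, and that density $\exp(-(\log N)^c)$ suffices for monomials. In particular, every set with divergent reciprocal sum contains these progressions.

## 1. Introduction

Write $[X]=\mathbb Z\cap(0,X]$. Let $P_1,\dots,P_k\in\mathbb Z[y]$ have zero constant terms. Bergelson and Leibman [BL] proved that every set of positive upper density contains a progression $x,x+P_1(y),\dots,x+P_k(y)$ with $y\ne0$. Wooley and Ziegler [WZ, Theorem 1.1] showed that one may take $y=p-1$, or $y=p+1$, with $p$ prime. Frantzikinakis, Host and Kra [FHK] extended this to higher dimensions.

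These theorems are qualitative. For $k\ge2$ polynomials of distinct degrees, the following densities of $E\subset[N]$ are known to suffice. Here $c>0$ is a small constant depending on the polynomials.

- For integer $y$, density $(\log\log N)^{-c}$ suffices, by Peluse [Pe]. This was improved to $(\log N)^{-c}$ by Peluse and Prendiville [PP] for $x,x+y,x+y^2$, and by Shao and Wang [SW] in general.
- For $y=p-1$, density $(\log N)^{-c}$ suffices, by Krause, Mousavi, Tao and Teräväinen [KMTT, Theorem 1.2]. Mousavi [Mo] obtained a bound of the same shape with a further restriction on $p$.

Stronger bounds are known for two-term patterns, for example in [Gr, GS], and for arithmetic progressions with unrestricted difference [OA].

We take the prime itself as the variable. Call $P_1,\dots,P_k\in\mathbb Z[n]$ *admissible* if for every $q\ge1$ there is an $n$ coprime to $q$ with $q\mid P_j(n)$ for all $j$. Families vanishing at $1$, or at $-1$, are admissible, and these are the families in [WZ]. The sets $q^t\mathbb Z$ show that admissibility is necessary for the next theorem, even at positive density.

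**Theorem A.** *Let $P_1,\dots,P_k$ be admissible, with distinct positive degrees, and let $A>0$. For all sufficiently large $N$, every $E\subset[N]$ with*
$$|E|\ge N(\log N)^{-A}$$
*contains distinct integers $x,x+P_1(p),\dots,x+P_k(p)$ with $p$ prime.*

**Theorem B.** *Let $1\le d_1<\dots<d_k$, let $a_1,\dots,a_k$ be nonzero integers, and let $\rho\in\{1,-1\}$. There is $c>0$ such that, for all sufficiently large $N$, every $E\subset[N]$ with*
$$|E|\ge N\exp(-(\log N)^c)$$
*contains distinct integers $x,\ x+a_1(p-\rho)^{d_1},\dots,\ x+a_k(p-\rho)^{d_k}$ with $p$ prime.*

In both theorems the proof gives $p\ge\exp(\sqrt{\log N})$. If $\sum_{n\in E}1/n=\infty$, then $|E\cap[N]|\ge N/\log^2N$ for infinitely many $N$. This gives the following.

**Corollary C.** *Let $P_1,\dots,P_k\in\mathbb Z[y]$ have distinct positive degrees and zero constant terms. If $E\subset\mathbb N$ and $\sum_{n\in E}1/n=\infty$, then*
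$$E\cap(E-P_1(p-1))\cap\dots\cap(E-P_k(p-1))\ne\emptyset$$
*for infinitely many primes $p$. The same holds with $p+1$.*

To my knowledge, these results are new for every $k\ge2$ even without the primality requirement. For example, Theorem B gives a quasipolynomial bound for sets lacking $x,x+y,x+y^2$. Theorem A also recovers, from density alone, the distinct-degree cases of the theorems of Tao–Ziegler [TZ] and Lê–Wolf [LW] on progressions inside the primes. Families with repeated degrees are not treated here.

**Method.** Let $E$ have density $\delta$. We find a set of only $\log^{O(1)}(3/\delta)$ exceptional primes, and a set $Z$ of density $\gg\delta^{O(1)}$ defined by intervals and by congruences at those primes. On $Z$, the set $E$ is well spread modulo all other primes. A level-$d$ inequality and a multilinear Weyl inequality then show that progressions in $Z$ lift to progressions in $E$ with prime parameter (Proposition 5.1). Since $Z$ involves so few primes, progressions in $Z$ can be found by short increment arguments (Sections 6 and 7).

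The use of level-$d$ inequalities [KLLM, KLM] in the integers is due to Green and Sawhney [GS]; we prove the variant we need. The separation of real and arithmetic variables is in the spirit of [KMT]. The cells we use are the local factors of [PP, SW].

## 2. Notation and quoted results

Fix an admissible family with degrees $d_1<\dots<d_k=d$. Put $P_0=0$ and $d_0=d_1$. By compactness the family has a common root $\rho\in\widehat{\mathbb Z}^\times$. In Theorem B we take the given $\rho=\pm1$. Constants may depend on the family, and $N$ is always sufficiently large.

Write $e(t)=\exp(2\pi it)$. For finitely supported $f:\mathbb Z\to\mathbb C$ put $\int f=N^{-1}\sum_xf(x)$, and define $\|f\|_p$ accordingly. For periodic functions, norms are defined using the mean value. Set
$$\mathcal C_M(\theta;f_0,\dots,f_k)=\mathbb E_{n\in[M]}\,\theta(n)\int\prod_{j=0}^kf_j(x+P_j(n))\,dx .$$
For functions with a common period $q$, set
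$$\mathcal C_\infty(\theta;h_0,\dots,h_k)=\mathbb E_{x,n\bmod q}\,\theta(n)\prod_{j=0}^kh_j(x+P_j(n)).$$
We write $\mathcal C_M(\theta;f)$ when all the $f_j$ equal $f$.

A trigonometric polynomial has *size* $R\ge1$ if its frequencies are rationals of denominator at most $R$ and the absolute values of its coefficients sum to at most $R$. Let $\mathfrak M(Q,\kappa)\subset\mathbb R/\mathbb Z$ be the closed $\kappa$-neighbourhood of the rationals of denominator at most $Q$. We use the usual normalised Gowers norms $U^s[M]$.

We rely on four results.

**(I) The multilinear Weyl inequality** of Kosz, Mirek, Peluse, Wan and Wright [KMPWW]. Let $P_1,\dots,P_k$ be any integer polynomials of distinct positive degrees $d_j$. Let $1<p_j<\infty$ and $1/p=\sum_j1/p_j<1$. There is $c>0$ with the following property. If $Q,M\ge1$ and the Fourier transform of $F_i\in\ell^2(\mathbb Z^k)$ in the $i$th variable vanishes on $\mathfrak M(Q,QM^{-d_i})$, then
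$$\Big\|\mathbb E_{M/2<n\le M}\prod_{j=1}^kF_j(x+P_j(n)\mathbf e_j)\Big\|_{\ell^p(\mathbb Z^k)}\ll(Q^{-c}+M^{-c})\prod_{j=1}^k\|F_j\|_{\ell^{p_j}} .$$

**(II) A generalised von Neumann theorem** of Teräväinen [Te, Theorem 4.2]. There is $s$ such that, for every weight $\theta$,
$$|\mathcal C_M(\theta;f_0,\dots,f_k)|\ll\|\theta\|_{U^s[M]}$$
whenever $M^d\le N$, all $|f_j|\le1$, and $f_0$ is supported in $[N]$. The cited statement is for intervals of length $O(M^d)$; split $[N]$ into such intervals. Letting $N=M^d\to\infty$ gives $|\mathcal C_\infty(\theta;h_0,\dots,h_k)|\ll\|\theta\|_{U^s(\mathbb Z/q)}$ for $q$-periodic functions with $|h_j|\le1$.

**(III) Uniformity of the primes.** Put
$$z=\exp((\log M)^{1/10}),\qquad\Lambda_z(n)=\prod_{p<z}\frac p{p-1}1_{p\nmid n}.$$
If there is a Siegel zero $\tilde\beta$ of level $z$, with real character $\tilde\chi$ of conductor $\tilde q$, put $\tilde\Lambda(n)=\Lambda_z(n)(1-\tilde\chi(n)n^{\tilde\beta-1})$. Otherwise put $\tilde\Lambda=\Lambda_z$. For some $c_0=c_0(s)\in(0,1)$,
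$$\|\Lambda-\tilde\Lambda\|_{U^s[M]}\ll\exp(-(\log M)^{c_0}),\qquad\|\tilde\Lambda-\Lambda_z\|_{U^s[M]}\ll\tilde q^{-c_0}.$$
The first bound is due to Leng [Le, Theorem 6]; see also [MTW, Proposition 4.6]. The second, relevant when the zero exists, is [TT, Theorem 2.5]. Classically, $1-\tilde\beta\gg1/\tilde q$.

**(IV) The multidimensional Bergelson–Leibman theorem** [BL]. Let $\mathbf v_1,\dots,\mathbf v_k:\mathbb Z\to\mathbb Z^D$ be polynomial maps vanishing at $0$, and let $\alpha>0$. There is $R$ such that every subset of $[R]^D$ of density at least $\alpha$ contains $u,u+\mathbf v_1(r),\dots,u+\mathbf v_k(r)$ for some $u$ and some $r\in[R]$. This is needed only for Theorem A.

We use (I) in the following form.

**Lemma 2.1.** *For any integer polynomials $P_j$ of distinct positive degrees $d_j$, there are $c_1\in(0,1)$ and $C_1\ge1$ as follows. Let $T_1,\dots,T_k$ be commuting invertible measure-preserving maps of a $\sigma$-finite space. Let $\sigma_i$ be the spectral measure of $f_i$ under $T_i$. If $1\le Q\le M$ and $\eta$ is a rational of denominator at most $R$, then for $1\le i\le k$,*
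$$\Big|\mathbb E_{n\in[M]}e(\eta n)\int f_0\prod_{j=1}^kf_j\circ T_j^{P_j(n)}\Big|\ll\Big(Q^{-c_1}\|f_i\|_2+\sigma_i\big(\mathfrak M(C_1RQ,QM^{-d_i})\big)^{1/2}\Big)\prod_{\substack{0\le j\le k\\ j\ne i}}\|f_j\|_{2k}.$$

*Proof.* First, (I) holds for the full average over $[M]$. To see this, bound the range $n\le MQ^{-1/(2d)}$ trivially, and apply (I) with $Q^{1/2}$ on the remaining dyadic ranges.

Take $p_i=2$ and split $F_i$ into its major and minor arc parts. Plancherel's theorem and Hölder's inequality give the lemma for $\eta=0$ and the coordinate shifts of $\mathbb Z^k$. This holds with any finite exponents $p_j$ satisfying $\sum_{j\ne i}1/p_j=1/2$ in place of $2k$.

Apply this to $F_j(u)=f_j(T_1^{u_1}\cdots T_k^{u_k}x)1_{[U]^k}(u)$. Integrate in $x$, use Hölder's inequality, divide by $U^k$, and let $U\to\infty$. The averaged spectral measures are the Fejér means of $\sigma_i$, and the major arcs are closed. This proves the case $\eta=0$ in general.

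Now let $\eta$ be arbitrary, and suppose that some $P_j(n)=an+a'$ is linear. Extend the space by a circle, with coordinate $t$, on which $T_j$ rotates by $\eta/a$ and the other maps act trivially. Multiply $f_j$ by $e(t)$ and $f_0$ by $e(-t)$. This produces the factor $e(\eta n)$, up to a constant phase, and translates $\sigma_j$ by $\eta/a$. The lemma follows with $C_1=|a|$.

If no $P_j$ is linear, first adjoin the polynomial $n$ with the identity map. Write $f_0$ as a product of two functions of modulus $|f_0|^{1/2}$, place one in the new position, and measure both in $L^{4k}$. ∎

On $\mathbb Z$, the spectral measure of $f$ under the unit shift is $d\sigma_f=N^{-1}|\widehat f(\xi)|^2d\xi$. Hence, for $\theta$ of size $R$ and $1\le Q\le M$,
$$|\mathcal C_M(\theta;f_0,\dots,f_k)|\ll R\Big(Q^{-c_1}\|f_i\|_2+\sigma_{f_i}\big(\mathfrak M(C_1RQ,QM^{-d_i})\big)^{1/2}\Big)\prod_{j\ne i}\|f_j\|_{2k}.\tag{2.1}$$
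After adjusting the constants, this also holds for $i=0$. Indeed, the substitution $x\mapsto x-P_1(n)$ gives the family $-P_1,P_2-P_1,\dots,P_k-P_1$, whose degrees are distinct.

Apply the same argument on $\mathbb Z/q$, with $Q/(C_1R)$ in place of $Q$, and let $M\to\infty$. We find that if, for some $i$, every frequency of $h_i$ has denominator greater than $Q$, then
$$|\mathcal C_\infty(\theta;h_0,\dots,h_k)|\ll R^2Q^{-c_1}\prod_j\|h_j\|_{2k}.\tag{2.2}$$
For $Q<C_1R$ this is just Hölder's inequality.

## 3. Cells and decoupling

Enlarging $N$ by a factor of at most $2$, assume that it is a power of $2$. Put
$$\ell=\log N,\qquad J=\lceil\ell^{1/2}\rceil,\qquad Y=2^J,\qquad H=2^{\lceil\ell^{3/4}\rceil}.$$
A quantity is *moderate* if it is at most $\exp(O(\ell^{2/3}))$. It is *negligible* if it is $O(H^{-c})$ for some constant $c>0$. A moderate multiple of a negligible quantity is negligible. A *scale* is an integer $M$ with $\exp(\ell^{9/10})\le M\le N^{1/d}$.

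In this section $M$ is a scale, and finitely supported functions are supported in $[O(N)]$.

A $(v,K)$-*cell* is a nonempty intersection of a residue class modulo $v$ with an interval $(jK,(j+1)K]$. Let $\Pi_{v,K}$ denote averaging over these cells. A function is $(v,K)$-*measurable* if it is constant on them. The $(1,H)$-cells are called *blocks*. If $u$ is $(v,K)$-measurable, $v\mid K$ and $v\mid a$, then considering each cell separately gives
$$\|u(\cdot+a)-u\|_1\le2|a|K^{-1}\|u\|_1.\tag{3.1}$$

**Lemma 3.1.** (a) *For all $u,\xi,\kappa,K$,*
$$\sigma_u([\xi-\kappa,\xi+\kappa])^{1/2}\le\|\Pi_{1,K}(u\,e(-\xi\,\cdot))\|_2+2\pi\kappa K\|u\|_2 .$$

(b) *Let $|f|\le1$ be $(V,H)$-measurable. Let $v\mid V$, $H\mid K$, $K\le N$, and put $u=f-\Pi_{v,K}f$. Suppose that $\xi$ has denominator $r$, where $r\mid v$ or $r\nmid V$. Then*
$$\sigma_u([\xi-\kappa,\xi+\kappa])^{1/2}\ll rV/H+\kappa K.$$

*Proof.* (a) We may assume $\xi=0$. The function $u'=u-\Pi_{1,K}u$ sums to zero on each $(1,K)$-cell. Its sequence of partial sums therefore has norm at most $K\|u\|_2$. The Fourier transform of $u'$ is $1-e(-\xi')$ times that of this sequence, at each frequency $\xi'$. Plancherel's theorem gives the claim.

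(b) If $r\mid v$, the first term in (a) vanishes. If $r\nmid V$, the sum of $e(-\xi x)$ over a $(V,H)$-cell is a geometric series of modulus at most $r$. As $u$ is $(V,H)$-measurable and bounded, the first term is then $O(rV/H)$. ∎

**Lemma 3.2.** *Let $V$ and the size of $\theta$ be moderate. Let $|f_j|\le1$ be $(V,H)$-measurable. Suppose that $H\mid K_j$ and $K_j\le M^{d_j-1/2}$. Then replacing each $f_j$ by $\Pi_{V,K_j}f_j$ changes $\mathcal C_M(\theta;f_0,\dots,f_k)$ negligibly.*

*Proof.* Replace one function at a time, using (2.1) with $Q=H^{1/10}$. There are $O(R^2Q^2)$ arcs, and Lemma 3.1(b) with $v=V$ applies to each. So the spectral term in (2.1) is $\ll RQ(RQV/H+QM^{-1/2})$, which is negligible. ∎

Call $g$ *locally structured* if on each block it agrees with a specified trigonometric polynomial of uniformly moderate size. We take this polynomial to be zero on blocks where $g$ vanishes. Write $g^{[x]}$ for the polynomial attached to the block containing $x$.

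**Lemma 3.3 (decoupling).** *Let $g_0,\dots,g_k$ be locally structured, and let $\theta$ have moderate size. Up to a negligible error,*
$$\mathcal C_M(\theta;g_0,\dots,g_k)=\mathbb E_{n\in[M]}\int\mathcal C_\infty\big(\theta;g_0^{[x+P_0(n)]},\dots,g_k^{[x+P_k(n)]}\big)\,dx .$$

*Proof.* By multilinearity we may assume that $\theta(n)=e(\eta_0n)$ and $g_j(x)=f_j(x)e(\xi_jx)$. Here the frequencies have moderate denominators, and $|f_j|\le1$ is constant on blocks.

The function $e(\eta_0n+\sum_j\xi_j(x+P_j(n)))$ has a moderate period $q$ in both variables. Expand it in characters modulo $q$. The constant term gives the right side. It remains to show that
$$S=\mathbb E_{n\in[M]}\int e(\xi x+\eta n)\prod_jf_j(x+P_j(n))\,dx$$
is negligible for each nonzero $(\xi,\eta)\in(q^{-1}\mathbb Z/\mathbb Z)^2$.

If $\xi\ne0$, substitute $x\mapsto x+1$. By (3.1), $|1-e(\xi)||S|\ll1/H$, so $S\ll q/H$.

If $\xi=0$, use Lemma 3.2 with $V=1$ to replace $f_j$ by $\Pi_{1,K_j}f_j$, where $K_j$ is the largest multiple of $H$ not exceeding $M^{d_j-1/2}$. We have $P_j(n+1)-P_j(n)\ll M^{d_j-1}$. By (3.1), the integral of the new product changes by $O(M^{-1/2})$ when $n$ increases by $1$. Since $\eta\ne0$, summation by parts bounds the new average by $O(qM^{-1/2})$. ∎

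## 4. Estimates for periodic functions

### Sieve weights

Put
$$\lambda_p(n)=\frac p{p-1}1_{p\nmid n}-1=-\frac1{p-1}\sum_{a=1}^{p-1}e(an/p),$$
and put $\lambda_r=\prod_{p\mid r}\lambda_p$ for squarefree $r$. For a finite set $\mathcal S$ of primes, write
$$\vartheta=\prod_{p\in\mathcal S}(1+\lambda_p)=\sum_r\lambda_r,\qquad\vartheta_{\le R}=\sum_{r\le R}\lambda_r,$$
where $r$ runs over squarefree products of primes in $\mathcal S$. For $R\ge1$, the function $\vartheta_{\le R}$ is real, has mean $1$, and has size $R$.

**Lemma 4.1.** *There is $c_2>0$ such that the following holds uniformly in $\mathcal S$ and $R,Q\ge1$. If, for some $i$, every frequency of $h_i$ has denominator greater than $Q$, then*
$$|\mathcal C_\infty(\vartheta_{\le R};h_0,\dots,h_k)|\ll Q^{-c_2}\prod_j\|h_j\|_{2k+2}.$$

*Proof.* Normalise so that $\|h_j\|_{2k+2}=1$. By (2.2), the terms with $r\le Q^{c_1/4}$ contribute $O(Q^{-c_1/2})$. Split the other terms into dyadic pieces $\theta_X$, consisting of terms with $X<r\le2X$. It suffices to show that each piece contributes $O(X^{-c})$ for some $c>0$.

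By orthogonality, $\|\theta_X\|_2^2\le\sum_{X<r\le2X}1/\varphi(r)\ll1$.

Expand $\|\theta_X\|_{U^s}^{2^s}$ as a sum over tuples $(r_\omega)_{\omega\in\{0,1\}^s}$. Each term factors over the primes dividing $r=\operatorname{lcm}(r_\omega)$, and $r>X$. The factor at $p$ vanishes if $p$ divides exactly one $r_\omega$. Otherwise it has modulus at most $4/p^2$. This is because $|\lambda_p|\le1$, $\mathbb E|\lambda_p|=2/p$, and any two vertices of a random cube modulo $p$ are independent. Therefore
$$\|\theta_X\|_{U^s}^{2^s}\le\sum_{r>X}r^{-2}\prod_{p\mid r}(4\cdot2^{2^s})\ll X^{-1/2}.$$

Truncate each $h_j$ at height $U$. The discarded part has $L^{k+1}$ norm at most $1/U$. By (II) and Hölder's inequality, the contribution of $\theta_X$ is
$$\ll U^{k+1}X^{-2^{-s-1}}+U^{-1}.$$
Take $U$ to be a small power of $X$. ∎

### A level inequality

The next lemma is a form of hypercontractivity for global functions [KLLM]. It uses Bourgain's symmetrisation argument; see [OD, Chapter 10].

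**Lemma 4.2.** *On a finite product of probability spaces, let $g=\sum_{|S|\le D}g_S$ be real. Suppose that $g_S$ depends only on the coordinates in $S$, and has mean zero in each of them. Put*
$$\Delta=\sup_{T,\,x_T}\ \sum_{S\supseteq T}\mathbb E[g_S^2\mid x_T].$$
*Then $\|g\|_m\le(3m)^D\Delta^{1/2}$ for every even $m\ge2$.*

*Proof.* Let $X$ have mean zero, let $X'$ be an independent copy, and let $\epsilon$ be an independent random sign. For any constant $a$, convexity gives
$$\|a+X\|_m\le\|a+\epsilon(X-X')\|_m\le\|a+2\epsilon X\|_m.$$
Apply this in each coordinate. Then apply Bonami's inequality [OD, Theorem 9.21] to the signs. We obtain
$$\|g\|_m\le(2\sqrt m)^D\Big\|\sum_Sg_S^2\Big\|_{m/2}^{1/2}.$$

Put $t=m/2$. Given at most $t-1$ of the sets $S$, their union $U$ has at most $tD$ elements. It therefore has at most $(\mathrm et)^D$ subsets of size at most $D$. Grouping terms according to $S\cap U$ gives
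$$\mathbb E\Big[\sum_Sg_S^2\ \Big|\ x_U\Big]\le(\mathrm et)^D\Delta.$$
Expanding the $t$th power one factor at a time gives $\|\sum_Sg_S^2\|_t\le(\mathrm et)^D\Delta$. The lemma follows since $\sqrt{2\mathrm e}<3$. ∎

**Lemma 4.3.** *Let $m\ge2$ be even, $w\ge2$, and $K,Q\ge1$. Let $C$ be an arithmetic progression with $|C|\ge Q^{3m}$, whose common difference $V$ is divisible by every prime $p\le w$. Let $\psi:C\to[0,\mathrm e^m]$, and put $\psi_{r,b}=r1_{b\bmod r}\,\psi$. Suppose that*
$$\mathbb E_C\psi_{r,b}\le K\qquad\text{for all }b\text{ and all }r\le Q\text{ coprime to }V.$$
*For $(r,V)=1$, $X\ge1$ and $rX\le Q$, define*
$$g(x)=g_{r,b,X}(x)=\sum_\xi\big(\mathbb E_{n\in C}\,\psi_{r,b}(n)e(-\xi n)\big)e(\xi x).$$
*The sum is over $\xi\in\mathbb Q/\mathbb Z$ whose denominator is at most $X$ and coprime to $rV$. Then, with $D=\lfloor\log X/\log w\rfloor$,*
$$\mathbb E_C\,r1_{b\bmod r}\,g^m\le2\|g\|_m^m,\qquad\|g\|_2\le4K(12m)^D,\qquad\|g\|_m\le4K(12m)^{2D}.$$

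*Proof.* The function $g$ is real. By the Chinese remainder theorem, $r1_{b\bmod r}g^m$ has mean value $\|g\|_m^m$. It is a sum of at most $rX^{2m}$ characters, with coefficients of modulus at most $\|g\|_m^m$. Their denominators are at most $rX^m$ and coprime to $V$. So each nonconstant character has average at most $rX^m/|C|$ in modulus on $C$. As $r^2X^{3m}\le|C|$, the first bound follows.

Hölder's inequality now gives
$$\|g\|_2^2=\mathbb E_C\psi_{r,b}\,g\le(\mathbb E_C\psi_{r,b})^{1-1/m}(\mathbb E_C\psi_{r,b}\,g^m)^{1/m}\le4K\|g\|_m.\tag{4.1}$$

We prove the other two bounds by induction on $D$, for all $r,b,X$ simultaneously. View $g$ as a function on a product of cyclic groups, one for each prime. Let $g_S$ collect the frequencies whose denominator has $S$ as its set of prime factors. Every denominator has at most $D$ prime factors, counted with multiplicity, so Lemma 4.2 applies.

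The set $T=\emptyset$ contributes $\|g\|_2^2$ to $\Delta$, and it is the only set that matters when $D=0$. Suppose that $T\ne\emptyset$, and fix $x_T$. By orthogonality, the sum defining $\Delta$ equals $\|\sum_{S\supseteq T}g_S(x_T,\cdot)\|_2^2$.

Write each denominator occurring here as $uq$, where $u$ has set of prime factors $T$ and $(u,q)=1$. Use the Ramanujan sum identity
$$\sum_{a\bmod u,\ (a,u)=1}e(a(x-n)/u)=\sum_{v\mid u}\mu(u/v)\,v1_{n\equiv x\ (\mathrm{mod}\ v)}.$$
It gives
$$\sum_{S\supseteq T}g_S(x_T,\cdot)=\sum_u\sum_{v\mid u}\mu(u/v)\,G_{u,v}.$$
Here $G_{u,v}$ is the part of $g_{rv,b',X/u}$ with denominators coprime to $u$, and $b'$ is determined by $b'\equiv b\pmod r$ and $b'\equiv x\pmod v$.

There are at most $\binom D{|T|}\le2^D$ values of $u$. For each, at most $2^D$ values of $v$ contribute. Since $u>w$ and $rv(X/u)\le Q$, the induction hypothesis gives $\|G_{u,v}\|_2\le\Gamma$, where $\Gamma=4K(12m)^D$. Thus $\Delta^{1/2}\le4^D\max(\|g\|_2,\Gamma)$, and Lemma 4.2 yields
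$$\|g\|_m\le(12m)^D\max(\|g\|_2,\Gamma).$$
By (4.1), $\|g\|_2^2\le\Gamma\max(\|g\|_2,\Gamma)$. Hence $\|g\|_2\le\Gamma$, and both bounds follow. ∎

## 5. Reduction to a few primes

**Proposition 5.1.** *There are constants $\nu,C_2\ge1$ and $\gamma\in(0,1/100)$ with the following property. Let $E\subset[N]$ have density $\delta$, put $L=\log(3/\delta)$, and suppose that $L^{C_2}\le\ell^\gamma$. Then there exist*

- *an even squarefree integer $W$ with $\log W\ll L^{C_2}$, and*
- *a union $Z\subset[N]$ of $(V,H)$-cells, where $V=W^J$, with $|Z|\ge\frac12\delta^\nu N$,*

*such that the following holds. If some scale $M$ satisfies*
$$\mathcal C_M(1_{\rho\bmod W};1_Z)\ge\exp(-\ell^\gamma),\tag{5.1}$$
*then $E$ contains distinct integers $x,x+P_1(p),\dots,x+P_k(p)$ with $p\ge M^{1/2}$ prime.*

*Proof.* Set
$$\varepsilon=\frac{\min(c_1,c_2)}{8(k+1)},\qquad\nu=\frac6\varepsilon,\qquad C_2=\frac2\varepsilon,\qquad\gamma=\frac{c_0}{100}.$$
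Let $m$ be the least even integer with $m\ge\max(L,2k+2)$. Put $w=\lceil(C_3m)^{2/\varepsilon}\rceil$, where $C_3\ge12$ is a large constant. Put $W_0=\prod_{p\le w}p$ and $f=1_E$.

**Step 1: choice of $W$ and $Z$.** Among the squarefree multiples $W$ of $W_0$, choose one maximising
$$W^{-\varepsilon/2}\|\Pi_{W^J,H}f\|_\nu .$$
The norm always lies in $[\delta,1]$. So a maximiser exists, and it satisfies $W\le W_0\delta^{-2/\varepsilon}$. In particular, $\log W\ll L^{C_2}$. Both $V=W^J$ and $Y^{3m}$ are moderate, so every $(V,H)$-cell has more than $Y^{3m}$ elements.

Put $F=\Pi_{V,H}f$. Let $1<r\le Y$ be coprime to $W$, so that $r>w$. Then $Vr$ divides $(W\operatorname{rad}r)^J$, and maximality gives
$$\|\Pi_{Vr,H}f\|_\nu\le r^{\varepsilon/2}\|F\|_\nu .$$

Call a $(V,H)$-cell $C$ *$r$-bad* if $f$ has mean greater than $r^\varepsilon F(C)$ on the intersection of $C$ with some class modulo $r$. Each such intersection occupies a proportion of $C$ between $1/(2r)$ and $2/r$. Therefore
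$$\int_{r\text{-bad cells}}F^\nu\le2r^{1-\varepsilon\nu}\|\Pi_{Vr,H}f\|_\nu^\nu\le2r^{-2}\|F\|_\nu^\nu.$$
Summing over $r>w$, the bad cells carry at most a quarter of $\int F^\nu$. So do the cells with $F<\delta/2$. Let $Z$ be the union of the remaining cells. Then
$$|Z|/N\ge\int_ZF^\nu\ge\tfrac12\delta^\nu.$$

Put $\psi=1_Zf/F$, so that $0\le\psi\le(2/\delta)f$. On each cell $C\subset Z$, the function $\psi$ has mean $1$, and $\mathbb E_C\psi_{r,b}\le2r^\varepsilon$ for all $r\le Y$ coprime to $W$.

**Step 2: counting in the periodic model.** For a cell $C\subset Z$ and $1\le Q\le Y$, let $g_{C,Q}$ be the function $g_{1,0,Q}$ of Lemma 4.3. Write $g_C=g_{C,Y}$. Apply the lemma with $K=2Q^\varepsilon$. Our choice of $w$ ensures that $(12m)^{2D}\le Q^\varepsilon$, so
$$\|g_{C,Q}\|_m\le8Q^{2\varepsilon},\qquad(\mathbb E_C\,g_C^m)^{1/m}\le16Y^{2\varepsilon}.\tag{5.2}$$

Let $M$ be a scale satisfying (5.1), and let $z$ be as in (III). Define $\vartheta$ using the primes $p<z$ that do not divide $W$. Put $R=\exp(\ell^{1/4})$. We claim that, for all cells $C^{(0)},\dots,C^{(k)}\subset Z$,
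$$\mathcal C_\infty(\vartheta_{\le R};g_{C^{(0)}},\dots,g_{C^{(k)}})\ge\tfrac12.\tag{5.3}$$

We have $g_{C,w}=1$, so the form equals $1$ when every cutoff is $w$. Raise the cutoffs from $Q$ to $\min(2Q,Y)$, one function at a time. By Lemma 4.1 and (5.2), this changes the form by
$$\ll Q^{-c_2+2\varepsilon(k+1)}\le Q^{-c_2/2}.$$
The total change over $Q=w,2w,4w,\dots$ is $O(w^{-c_2/2})$. This proves (5.3) when $C_3$ is large enough.

**Step 3: return to the integers.** Put
$$g=\sum_{C\subset Z}1_Cg_C,\qquad\theta=1_{\rho\bmod W}\,\vartheta_{\le R}.$$
The weight $\theta$ has size $WR=Y^{o(1)}$. Both $\psi$ and $g$ are supported in $[N]$, and both have $L^m$ norm $O(Y^{2\varepsilon})$.

Let $\xi$ have denominator at most $Y$. Write $\xi=\xi_1+\xi_2$, where the denominator of $\xi_1$ divides $V$, and that of $\xi_2$ is at most $Y$ and coprime to $V$. On a cell $C\subset Z$, the character $e(\xi_1x)$ is constant. The coefficient of $g_C$ at $\xi_2$ is $\mathbb E_C\psi\,e(-\xi_2\,\cdot)$. It has at most $Y^2$ other coefficients, each of modulus at most $1$. Summing geometric series, we find
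$$\mathbb E_C(\psi-g)\,e(-\xi\,\cdot)\ll Y^4/|C|.$$
By Lemma 3.1(a) with $K=H$, the mass $\sigma_{\psi-g}(\mathfrak M(Y,Y/M))$ is negligible. Apply (2.1) to one function at a time, with $Q=Y/(C_1WR)\ge Y^{1/2}$. This gives
$$|\mathcal C_M(\theta;\psi)-\mathcal C_M(\theta;g)|\ll WR\,Y^{-c_1/2+2\varepsilon(k+1)}\ll Y^{-c_1/8}.\tag{5.4}$$

Both $g$ and $1_Z$ are locally structured. Indeed, let $C(x,b)$ be the cell of class $b$ modulo $V$ in the block of $x$. Then we may take
$$g^{[x]}=\sum_{b:\,C(x,b)\subset Z}1_{b\bmod V}\,g_{C(x,b)},\qquad1_Z^{[x]}=\sum_{b:\,C(x,b)\subset Z}1_{b\bmod V}.$$
The periods of $\vartheta_{\le R}$ and of the $g_C$ are coprime to $V$. Fix the residues modulo $V$ of the two variables in $\mathcal C_\infty$, and apply (5.3). For all $x_0,\dots,x_k$ we obtain
$$\mathcal C_\infty(\theta;g^{[x_0]},\dots,g^{[x_k]})\ge\tfrac12\,\mathcal C_\infty(1_{\rho\bmod W};1_Z^{[x_0]},\dots,1_Z^{[x_k]}).$$
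Applying Lemma 3.3 to both sides gives
$$\mathcal C_M(\theta;g)\ge\tfrac12\,\mathcal C_M(1_{\rho\bmod W};1_Z)-O(H^{-c}).\tag{5.5}$$

**Step 4: the primes.** For $p<z$ we have $p^{\ell^{-1/10}}\le3$. Rankin's trick therefore gives
$$|\vartheta-\vartheta_{\le R}|(n)\le R^{-\ell^{-1/10}}\prod_{p<z}\Big(1+\frac3{p-1}\Big)(1+3\cdot1_{p\mid n}).$$
The average of the right side over $[M]$ is $\ll(\log z)^6\exp(-\ell^{3/20})$.

Since $\rho$ is a unit, $\Lambda_z\ge1_{\rho\bmod W}\vartheta\ge0$. Also $f\ge(\delta/2)\psi$. Combining these facts with (5.1), (5.4) and (5.5), we obtain
$$\tau:=\mathcal C_M(\Lambda_z;f)\ge\tfrac14(\delta/2)^{k+1}\exp(-\ell^\gamma)\ge\exp(-O(\ell^\gamma)).$$

Suppose that there is a Siegel zero. For $n\ge2$,
$$\tilde\Lambda(n)\ge(1-2^{\tilde\beta-1})\Lambda_z(n)\gg\Lambda_z(n)/\tilde q.$$
The term $n=1$ contributes only $O(\ell/M)$ to $\tau$, so $\mathcal C_M(\tilde\Lambda;f)\gg\tau/\tilde q$. By (II) and (III), we also have $\mathcal C_M(\tilde\Lambda;f)\ge\tau-O(\tilde q^{-c_0})$. Use the second bound if $\tilde q$ exceeds a large multiple of $\tau^{-1/c_0}$, and the first otherwise. Then
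$$\mathcal C_M(\tilde\Lambda;f)\gg\tau^{1+1/c_0}.$$
If there is no Siegel zero, then $\mathcal C_M(\tilde\Lambda;f)=\tau$. In either case, (II) and (III) give
$$\mathcal C_M(\Lambda;f)\ge\exp(-O(\ell^\gamma))-O(\exp(-\ell^{9c_0/10}))\ge\exp(-O(\ell^\gamma)).$$

Proper prime powers and the primes below $M^{1/2}$ contribute $O(M^{-1/2})$. So some prime $p\ge M^{1/2}$ gives a progression in $E$. Its terms are distinct because $p$ is large. ∎

It remains to verify (5.1). In the last two sections, $W,V,Z$ are given by Proposition 5.1, and
$$h=1_Z,\qquad\beta=\int h\ge\tfrac12\delta^\nu,\qquad B=VH.$$
Thus $\log(2/\beta)\ll L$ and $\log B\ll\ell^{3/4}$. For $K\le N$, the function $\Pi_{v,K}h$ has integral $\beta$ and is supported in $[2N]$.

## 6. Proof of Theorem B

Here $P_j(n)=a_j(n-\rho)^{d_j}$. Taking $c$ small, we may assume that $L^{C_2+3}\le\ell^\gamma$. We will apply Lemma 2.1 to the monomials $a_jy^{d_j}$, and $c_1,C_1$ now denote the constants for that family.

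Let $C_4$ be a large constant, and put
$$\alpha=\frac1{30k},\qquad Q=(2/\beta)^{C_4},\qquad j_0=\lceil\log_2(C_1Q)\rceil,\qquad t_0=\lceil2k\alpha^{-2}\log(2/\beta)\rceil .$$
Let $M_0$ be the largest power of $B$ not exceeding $N^{1/(2d)}$. For $0\le t\le t_0$ and $1\le i\le k$, define
$$q_t=W^{1+j_0t},\qquad M_t=M_0B^{-2t},\qquad K_{i,t}=BM_t^{d_i},\qquad h_{i,t}=\Pi_{q_t^{d_i},K_{i,t}}h.$$
Since $j_0,t_0\ll L$, each $M_t$ is a scale and each $q_t^d$ divides $V$. Also $K_{i,t}\le N$. For each $i$, the partitions into cells refine one another as $t$ increases.

**Choice of $t$.** By Jensen's inequality,
$$\mathcal H_t=\sum_{i=1}^k\beta^{-1}\int h_{i,t}\log h_{i,t}$$
lies in $[-k\log(2/\beta),0]$. By Pinsker's inequality,
$$\mathcal H_{t+1}-\mathcal H_t=\sum_i\beta^{-1}\int h_{i,t+1}\log\frac{h_{i,t+1}}{h_{i,t}}\ge\frac1{2\beta^2}\sum_i\|h_{i,t+1}-h_{i,t}\|_1^2 .$$
So we can fix $t<t_0$ such that the functions $u_i=h_{i,t+1}$ satisfy
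$$\|u_i-h_{i,t}\|_1\le\alpha\beta\qquad(1\le i\le k).\tag{6.1}$$
Define
$$\mathcal A(f_1,\dots,f_k)=\mathbb E_{y\in[M_t/q_t]}\int h(x)\prod_{i=1}^kf_i(x+a_iq_t^{d_i}y^{d_i})\,dx.$$

**Replacing $h$ by the $u_i$.** Apply Lemma 2.1 with $\eta=0$, taking $T_i$ to be translation by $q_t^{d_i}$. Its constants do not depend on the transformations.

The spectral term for $h-u_i$ involves $\sigma_{h-u_i}$ on a moderate number of arcs of radius $QM_t^{-d_i}$. Each centre has denominator dividing $rq_t^{d_i}$ for some $r\le C_1Q$. If this denominator divides $V$, then it divides $W^{j_0}q_t^{d_i}$, and hence divides $q_{t+1}^{d_i}$. So Lemma 3.1(b) applies to every arc. Since $QM_t^{-d_i}K_{i,t+1}\le Q/B$, the spectral term is negligible. Replacing one function at a time, we obtain
$$\mathcal A(h,\dots,h)=\mathcal A(u_1,\dots,u_k)+O(Q^{-c_1}+H^{-c}).\tag{6.2}$$

**The main term.** Fix $i$ and $y$. Write $a=a_iq_t^{d_i}y^{d_i}$, $v=q_{t+1}^{d_i}$ and $K=K_{i,t+1}$. For $j\in\{-1,0,1\}$, the shift $a+jK$ is a multiple of $q_t^{d_i}$ and has size $O(K_{i,t}/B)$. By (3.1) and (6.1),
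$$\|u_i(\cdot+a+jK)-u_i\|_1\le3\alpha\beta .$$

Let $G=\{x:u_i(x+a)<\alpha\beta\}$. Let $G'$ be the union of the $(v,K)$-cells meeting $G$. Since $v\mid K$, every $x\in G'$ satisfies $u_i(x+a+jK)<\alpha\beta$ for some $j\in\{-1,0,1\}$. As $u_i$ is supported in $[2N]$,
$$\int_Gh\le\int_{G'}h=\int_{G'}u_i\le\sum_{j=-1}^1\big(\|u_i(\cdot+a+jK)-u_i\|_1+2\alpha\beta\big)\le15\alpha\beta.$$

Sum this over $i$. For each $y$, at least half of the points $x\in Z$ satisfy $u_i(x+a_iq_t^{d_i}y^{d_i})\ge\alpha\beta$ for all $i$. Hence
$$\mathcal A(u_1,\dots,u_k)\ge\tfrac12\alpha^k\beta^{k+1}.$$
For large $C_4$, (6.2) now gives $\mathcal A(h,\dots,h)\gg\beta^{k+1}$. Substituting $n=\rho+q_ty$, we conclude that
$$\mathcal C_{M_t}(1_{\rho\bmod W};h)\ge q_t^{-1}\mathcal A(h,\dots,h)-M_t^{-1}\ge\exp(-O(L^{C_2+2})).$$
Since $L^{C_2+2}=o(\ell^\gamma)$, this implies (5.1). Theorem B follows. ∎

## 7. Proof of Theorem A

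For general polynomials the rescaling used above is unavailable. For example, when $q\mid y$, the pattern $x,x+y,x+2y+y^2,\dots,x+ky+y^k$ is an arithmetic progression modulo $q^2$. We handle such local behaviour using (IV).

Constants may now depend on $A$. Since $\delta\gg\ell^{-A}$, we have $\beta\ge\ell^{-O(1)}$ and $\log W\le(\log\ell)^{O(1)}$. Put
$$b=\lceil3/c_1\rceil,\qquad t_0=\Big\lceil\frac{\log(2/\beta)}{\log\Gamma}\Big\rceil,$$
where the constant $\Gamma\ge2$ is so large that $(3db)^{t_0}\ll\ell^{\gamma/2}$. For $0\le t\le t_0$, put
$$j_t=b^t\lceil(\log\ell)^2\rceil,\qquad q_t=W^{j_t}.$$
Let $K_{t_0}$ be the least power of $B$ exceeding $\exp(\ell^{9/10})$, and put $K_t=K_{t+1}^{3d}$ for $t<t_0$. Then
$$q_t\mid V,\qquad\log q_t\le\ell^{2\gamma/3},\qquad K_t\le N.$$

Put $h_t=\Pi_{q_t,K_t}h$. The underlying partitions refine one another as $t$ increases, and $\beta/\sqrt2\le\|h_t\|_2\le1$. So we can fix $t<t_0$ with
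$$\|h_{t+1}\|_2\le\Gamma\|h_t\|_2.\tag{7.1}$$
Take $M=K_{t+1}^2$, which is a scale, and $\theta=q_t1_{\rho\bmod q_t}$.

**Step 1: replacing $h$ by $h_{t+1}$.** We claim that
$$\mathcal C_M(\theta;h)=\mathcal C_M(\theta;h_{t+1})+o(\beta^{k+1}).\tag{7.2}$$

By Lemma 3.2 we may first replace $h$ by $h'=\Pi_{V,K_{t+1}}h$. On each block, $h'$ agrees with a function on $\mathbb Z/V$. Since $V\mid K_{t+1}$, the function $h_{t+1}$ agrees there with the average of that function over classes modulo $q_{t+1}$. By Lemma 3.3, it suffices to show that this averaging changes $\mathcal C_\infty(\theta;\cdot)$ by $o(\beta^{k+1})$, uniformly for $1$-bounded functions on $\mathbb Z/V$.

Write $\mathbb Z/V=\prod_{p\mid W}\mathbb Z/p^J$. The weight $\theta$ is a product of nonnegative weights of mean $1$, and the weight at $p$ has size $p^{j_t}$. Perform the averaging one function and one prime at a time, fixing the other coordinates of $x$ and $n$.

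At the prime $p$, the part removed has only frequencies of denominator greater than $p^{bj_t}$. By (2.2), the form changes by $\ll p^{2j_t-c_1bj_t}\le p^{-j_t}$. The total change is $O(2^{-j_t})=o(\beta^{k+1})$. This proves (7.2).

**Step 2: removing constant terms.** Choose $\rho'\in[V]$ with $\rho'\equiv\rho\pmod V$, and write
$$P_j^*(y)=P_j(\rho'+y)-P_j(\rho')=\sum_{i=1}^da_{ji}y^i .$$
The coefficients $a_{ji}$ are $O(V^d)$. Each $P_j(\rho')$ is a multiple of $V$ of size $O(V^d)$. By (3.1), up to a negligible error,
$$\mathcal C_M(\theta;h_{t+1})=\mathbb E_{y\in[M],\,q_t\mid y}\int\prod_{j=0}^kh_{t+1}(x+P_j^*(y))\,dx.\tag{7.3}$$

**Step 3: counting in one cell.** Let $C$ be a $(q_t,K_t)$-cell. Let $S\subset C$ have relative density at least $\alpha=1/(8\Gamma^2)$. We claim that
$$\mathbb E_{y\in[M],\,q_t\mid y}\ \#\{x:x+P_j^*(y)\in S\text{ for }0\le j\le k\}\gg|C|.\tag{7.4}$$
The proof is the usual Varnavides averaging; compare [TZ, Theorem 3.2].

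Apply (IV), with density $\alpha/4$, to the maps $\mathbf v_j(r)=\sum_{i=1}^dr^i\mathbf e_{ji}\in\mathbb Z^{kd}$. The resulting $R$ depends only on $k,d,\Gamma$. For a multiple $y$ of $q_t$ in $[M/R]$, define
$$\pi_y(u)=\sum_{j,i}u_{ji}a_{ji}y^i.$$
Then $\pi_y(\mathbf v_j(r))=P_j^*(ry)$. On $[R]^{kd}$, the values of $\pi_y$ are multiples of $q_t$ of size $O(V^dM^d)=o(K_t)$. Therefore
$$\mathbb E_{x\in C}\,\mathbb E_{u\in[R]^{kd}}1_S(x+\pi_y(u))\ge\alpha/2.$$

So for at least $\alpha|C|/4$ points $x\in C$, the inner average is at least $\alpha/4$. For each such pair $(x,y)$, (IV) supplies $u$ and $r$ such that $(x',y')=(x+\pi_y(u),ry)$ is counted in (7.4). Each $(x',y')$ arises at most $R^{kd+1}$ times. This proves (7.4).

**Step 4: conclusion.** Call a $(q_t,K_t)$-cell $C$ *good* if $h_t(C)>0$ and
$$\mathbb E_C\,h_{t+1}^2\le2\Gamma^2h_t(C)^2.$$
By (7.1), the union $\mathcal G$ of the good cells satisfies
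$$\int_{\mathcal G}h_t^2\ge\tfrac12\|h_t\|_2^2\ge\beta^2/4.$$

In a good cell, the Paley–Zygmund inequality shows that the set where $h_{t+1}\ge h_t(C)/2$ has relative density at least $\alpha$. Apply (7.4) to these sets, and sum over the good cells. By Hölder's inequality, the right side of (7.3) is
$$\gg\int_{\mathcal G}h_t^{k+1}\gg\Big(\int_{\mathcal G}h_t^2\Big)^{(k+1)/2}\gg\beta^{k+1}.$$
Together with (7.2), this gives
$$\mathcal C_M(1_{\rho\bmod W};h)\ge q_t^{-1}\mathcal C_M(\theta;h)\gg\beta^{k+1}\exp(-\ell^{2\gamma/3}).$$
Thus (5.1) holds, and Theorem A follows from Proposition 5.1. ∎
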